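\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pro}{\mathbf{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ip}[1]{\langle #1\rangle}
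\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Critical KPZ limit of the bricklayers' process]{Critical KPZ limit of the two-dimensional bricklayers' process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, under a logarithmically weak scaling, the height function of the exponential bricklayers' process on $\Z^2$ converges to the Critical 2D KPZ Process, and that its exponential converges to the critical stochastic heat flow at a polynomial rate.
This gives an analogue of the Bertini--Giacomin theorem in the critical dimension.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we derive the critical two-dimensional Kardar--Parisi--Zhang (KPZ) equation from an interacting particle system. The system is the planar version of the exponential bricklayers' process \cite{Bal01,BKS12}. A column of bricks of height $h(x)\in\Z$ stands on each site $x\in\Z^2$, and it receives a new brick at a rate proportional to $\sum_{y\sim x}e^{\beta(h(y)-h(x))}$. We send $\beta\to0$ and observe the surface at distances $N$ and times $N^2$, where $N$ is of order $e^{\pi/\beta}$. On this scale the centered field $\beta h$ has a non-Gaussian limit.

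The KPZ equation \cite{KPZ86} on $\R^d$ reads
\begin{equation}\label{eq:KPZ}
 \partial_t\cH=\tfrac12\Delta\cH+\tfrac12|\nabla\cH|^2+\sqrt D\,\dot W,
\end{equation}
with $\dot W$ a space-time white noise. Formally, the Hopf--Cole transform $\cZ=e^{\cH}$ solves the stochastic heat equation (SHE)
\begin{equation}\label{eq:SHE}
 \partial_t\cZ=\tfrac12\Delta\cZ+\sqrt D\,\cZ\dot W.
\end{equation}
Passing from $\cH(t,x)$ to $\cH(N^2t,Nx)$ multiplies $D$ by $N^{2-d}$. In $d=1$ a growth model should therefore converge to \eqref{eq:KPZ} when its coupling is of order $1/N$. Bertini and Giacomin \cite{BG97} proved this for weakly asymmetric exclusion, and their theorem has been extended to other initial data and other particle systems, for example in \cite{ACQ11,DT16,CT17}.

In $d=2$ the equation is formally scale invariant. The relevant couplings are of order $1/\log N$, and a transition occurs at $D\sim2\pi/\log N$ \cite{BC98,CSZ17}. In a window around this value, Caravenna, Sun and Zygouras \cite{CSZ23} obtained from directed polymers a measure-valued solution of \eqref{eq:SHE}, the critical \emph{stochastic heat flow} (SHF). Tsai \cite{Tsa24} characterized the SHF and derived it from the mollified SHE. Its renormalized logarithm, the \emph{Critical 2D KPZ Process}, was constructed in \cite{BCC26} and shown there to be the limit of the free energy of Gaussian polymers.

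The known universality results for these objects concern linear systems and continuum equations. Drillick, Hou and Parekh \cite{DHP26} prove convergence to the SHF for a wide class of \emph{linear} stochastic flows. They ask about nonlinear dynamics, for which the Chapman--Kolmogorov property fails. The preprints \cite{NQ26,AS26} obtain the critical KPZ field from non-quadratic and asymmetric growth equations. To our knowledge, neither limit has been derived from a nonlinear particle system, so the two-dimensional counterpart of \cite{BG97} has been open. Theorems~\ref{thm:main} and \ref{thm:SHF} supply it, with an explicit critical window.

As in \cite{Gar88,BG97,CT17}, we begin with a microscopic Hopf--Cole transform, which has a linear drift and a quadratic bracket. Three difficulties remain in $d=2$.

First, the transform is not a linear flow, so the characterization in \cite{Tsa24} does not apply. Uniqueness for the martingale problem of the SHF is listed as open in \cite{DHP26}. We instead replace the particle system by the SHF over one short time interval after another. Lindeberg exchanges were used for the SHF in \cite{CSZ23}, and in the time variable in \cite{Tsa24}. Here we order the exchanges so that only the limit has to be linear.

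Second, the exchange requires a moment of order greater than two, at criticality. We obtain it from an explicit supersolution of the three-particle equation.

Third, passing to the logarithm requires lower tail bounds, and the Gaussian convexity used in \cite{BCC26} is not available. We prove a second moment bound which holds uniformly over \emph{all} height configurations, and restart it at stopping times. A similar use of stopping times for polymers appears in \cite{Jun22}.

Our proof depends on the exponential form of the rates. It does not cover general deposition rules, nor the nonlinear SHE singled out in \cite{DHP26}. All convergence statements are for finitely many times.

\subsubsection*{Outline}
Section~\ref{sect:main} defines the model, states the two theorems and reduces them to three propositions. Section~\ref{sect:dSHE} derives the discrete SHE and analyzes its covariance. Section~\ref{sect:mom} contains the moment and lower tail estimates. Section~\ref{sect:ex} carries out the exchange.

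\section{Definition of the Model and Results}\label{sect:main}

Let $\beta>0$, and put $q:=e^\beta$, $\kappa:=q-1$ and $\gamma:=2\kappa$. We write $Sf(x):=\frac14\sum_{y\sim x}f(y)$, so that $\Delta:=4(S-I)$ is the Laplacian on $\Z^2$. Let $p_t$ be the kernel of $e^{t\Delta/2}$, and let $g_t(x):=(2\pi t)^{-1}e^{-|x|^2/2t}$. Convolutions are written $p_tf$ and $g_tf$.

\begin{definition}
Let $\Pi_x$, $x\in\Z^2$, be independent unit Poisson processes on $(0,\infty)^2$, with natural filtration $\sF_t$. The \emph{bricklayers' process} started from $h_0:\Z^2\to\Z$ is the solution of
\begin{equation}\label{eq:def}
 h_t(x)=h_0(x)+\int_{(0,t]\times(0,\infty)}\ind_{\{v\le c_x(h_{s-})\}}\,\Pi_x(ds,dv),
 \qquad c_x(h):=\frac1{2\kappa}\sum_{y\sim x}q^{h(y)-h(x)}.
\end{equation}
\end{definition}

The next two statements are proved in Section~\ref{sect:dSHE}.

\begin{lemma}\label{lem:exist}
If $h_0$ is bounded above, then \eqref{eq:def} has a unique adapted solution for which $\sup_x\Ex q^{h_t(x)}$ is locally bounded in $t$. Moreover $\sup_x\Ex q^{nh_t(x)}$ is locally bounded for every $n\ge1$.
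\end{lemma}

\begin{proposition}\label{prop:dSHE}
The transform $Z_t(x):=e^{-2t}q^{h_t(x)}$ solves the discrete SHE
\begin{equation}\label{eq:dSHE}
 dZ_t=\tfrac12\Delta Z_t\,dt+dM_t,\qquad
 d\ip{M(x),M(y)}_t=\gamma\ind_{\{x=y\}}Z_t(x)\,SZ_t(x)\,dt,
\end{equation}
where $M(x)$ is a martingale with jumps $\kappa Z_{t-}(x)$.
\end{proposition}

\begin{remark}
The bracket in \eqref{eq:dSHE} is an indefinite quadratic form in $Z_t$. The variance of a linear function of the initial data is a nonnegative quadratic form. Hence no linear stochastic flow has the transition law of $Z$.
\end{remark}

Fix $\theta\in\R$. Let $\cZ_{s,t}(dx,dy)$ be the SHF with parameter $\theta$, in the normalization of \cite{Tsa24}, and let $\cZ_{s,t}(f,\varphi)$ be its integral against $f(x)\varphi(y)$. We use the following known facts. One further input, the expansion of the higher moments, is recalled in the proof of Lemma~\ref{lem:U}.

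\begin{enumerate}
\item[(F1)] \cite[Section~1]{Tsa24} The measures $\cZ_{s,t}$ are nonnegative and independent over disjoint time intervals. Their law is invariant under space-time translations. Diffusive rescaling of a time interval of length $t$ to length $1$ changes $\theta$ to $\theta+\log t$. For $s<t<t'$, the variable $\cZ_{s,t'}(f,\varphi)$ is the limit in probability of $\cZ_{s,t}(f,m_k*\cZ_{t,t'}(\cdot,\varphi))$ along an approximate identity $m_k$.
\item[(F2)] \cite{GQT21,Tsa24} The solution operators of \eqref{eq:SHE}, with the noise convolved in space with a compactly supported mollifier and $D$ tuned critically, converge to $\cZ$ as the mollification is removed. For test functions in $L^2$ the convergence holds in law and for all moments.
\item[(F3)] \cite{BC98,GQT21,Tsa24} We have $\Ex\cZ_{0,t}(f,\varphi)=\ip{g_tf,\varphi}$. The covariance of $\cZ_{0,t}(f,\varphi)$ and $\cZ_{0,t}(f,\varphi')$ is
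\begin{equation}\label{eq:covSHF}
 \int_{v\le t}\cJ(dv,dz)\int_0^{t-v}d\tau\int dy\,(g_\tau f)^2(y)\,\big(g_{t-v-\tau}\varphi\cdot g_{t-v-\tau}\varphi'\big)(y+z).
\end{equation}
Here $\cJ(dv,dz):=4\pi j(v)g_{v/2}(z)\,dv\,dz$ and $j(v):=\int_0^\infty v^{s-1}e^{\theta s}\Gamma(s)^{-1}ds$. The Laplace transform of $j$ is $1/(\log\lambda-\theta)$.
\item[(F4)] \cite[Theorem~1.8]{LX26} Let $\mathcal U_r$ be the uniform density on a disc of radius $r$. For each $t>0$, $\Ex[\cZ_{0,t}(1,\mathcal U_r)^{-1}]$ grows at most like a power of $\log(1/r)$ as $r\to0$.
\item[(F5)] \cite[Section~1.2]{BCC26} For $t>0$, bounded continuous $\fh$ and $\varphi\in C_c^\infty(\R^2)$, the limit
\[
 \cH_t(\fh,\varphi):=\lim_{r\to0}\int\varphi(x)\Big(\log\cZ_{0,t-r^2}\big(e^{\fh},g_{r^2}(\cdot-x)\big)-c_{t,r}\Big)dx
\]
exists in probability, where $c_{t,r}:=\Ex\log\cZ_{0,t-r^2}(1,g_{r^2})$. This is the Critical 2D KPZ Process. (The parameter $\vartheta$ of \cite{BCC26} is $\theta$ plus Euler's constant.)
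\end{enumerate}

Our weak scaling is $\beta\to0$, with the real number $N=N(\beta)$ defined by
\begin{equation}\label{eq:window}
 \pi\coth(\beta/2)=\log(32N^2)-\theta .
\end{equation}
Since $\coth(\beta/2)=1+4/\gamma$, this gives
\begin{equation}\label{eq:gamma}
 4\pi/\gamma=\log N^2+O(1).
\end{equation}
Throughout, $\beta$ is small. The initial condition is deterministic and may depend on $\beta$, and we assume that $\sup_x|\beta h_0(x)|$ is bounded uniformly in $\beta$. Let $[x]$ be the lattice point nearest to $x$, and set
\[
 \e:=1/N,\qquad u_t(x):=Z_{N^2t}([Nx]).
\]
The function $u_t$ is constant on squares of side $\e$, which we call \emph{cells}. Let $h^{\mathrm{flat}}$ be the process started from $0$, and define the scaled height
\[
 H^\beta_t(x):=\beta\big(h_{N^2t}([Nx])-\Ex h^{\mathrm{flat}}_{N^2t}(0)\big).
\]

\begin{theorem}\label{thm:main}
Suppose that $H^\beta_0$ converges uniformly to a bounded continuous function $\fh$. Then for all $t_1,\dots,t_m>0$ and $\varphi_1,\dots,\varphi_m\in C^\infty_c(\R^2)$,
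\[
 \big(\ip{H^\beta_{t_i},\varphi_i}\big)_{i\le m}\Longrightarrow\big(\cH_{t_i}(\fh,\varphi_i)\big)_{i\le m},\qquad\text{as }\beta\to0.
\]
\end{theorem}

For the Hopf--Cole transform we also have a rate. It is exponentially small in $1/\beta$.

\begin{theorem}\label{thm:SHF}
Let $t_1,\dots,t_m>0$ and $\varphi_1,\dots,\varphi_m\in C_c(\R^2)$. There is $C<\infty$ such that, for all $F\in C^3(\R^m)$ whose derivatives of orders $1,2,3$ are bounded by $1$,
\[
 \Big|\Ex F\big((\ip{u_{t_i},\varphi_i})_{i\le m}\big)-\Ex F\big((\cZ_{0,t_i}(u_0,\varphi_i))_{i\le m}\big)\Big|\le CN^{-3/100}.
\]
\end{theorem}

From now on, macroscopic times lie in a fixed interval $[0,t_*]$. Constants $c,C$ may depend on $\theta$, on $t_*$, on the times $t_i$ and on the bound on $\beta h_0$, but not on $\beta$. We write
\[
 A\lesssim B\quad\text{if, for every }\eta>0,\quad A\le C_\eta N^\eta B.
\]
We use the standard random walk estimates, valid for each fixed $K$ and each unit vector $e$:
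\begin{equation}\label{eq:hk}
\begin{gathered}
 p_t(x)+\sqrt{1+t}\,|p_t(x+e)-p_t(x)|\le\frac{C_K}{1+t}e^{-K|x|/\sqrt{1+t}},\\
 |p_t(x)-g_t(x)|\le Ct^{-3/2}\quad(t\ge1).
\end{gathered}
\end{equation}
The scaled kernel $P_s(x,y):=N^2p_{N^2s}([Nx]-[Ny])$ acts on functions and measures on $\R^2$. On the scaled lattice, $S$ averages over the four neighboring cells. Put $\chi_s(x):=s^{-1}e^{-3|x|/\sqrt s}$. The geometric mean of the bounds in \eqref{eq:hk} gives, for $s\ge\e^2$,
\begin{equation}\label{eq:lclt}
 |P_s(x,y)-g_s(x-y)|+|SP_s(x,y)-g_s(x-y)|\le C(\e^2/s)^{1/4}\chi_s(x-y).
\end{equation}

The theorems follow from three propositions. The first two are proved in Section~\ref{sect:mom}, and the third in Section~\ref{sect:ex}. For $a\in(0,1)$ we use the intermediate scale
\[
 R:=N^a,\qquad r:=R/N .
\]

\begin{proposition}\label{prop:mom}
Uniformly in $t\le t_*$ and $x\in\R^2$, we have $\|u_t(x)\|_3\lesssim1$ and $\|\log u_t(x)\|_2\lesssim1$.
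\end{proposition}

\begin{proposition}\label{prop:small}
Fix $t>0$ and let $\bar u:=P_{r^2}u_{t-r^2}$. Then
\[
 \lim_{a\to0}\limsup_{\beta\to0}\sup_x\Ex\Big[|\log u_t(x)-\log\bar u(x)|;\ \bar u(x)\ge R^{-1/8}\Big]=0.
\]
\end{proposition}

\begin{proposition}\label{prop:ex}
Fix $a\in(0,1)$ and $t_1,\dots,t_m>0$, and set
\[
 V_i(x):=g_{r^2}u_{t_i-r^2}(x),\qquad \cV_i(x):=\cZ_{0,t_i-r^2}\big(u_0,g_{r^2}(\cdot-x)\big).
\]
Let $F$ be as in Theorem~\ref{thm:SHF}, and let $\mu_i$ be signed measures of total variation at most $1$. Let $L\ge1$, and let $\ell_i\in C^3(\R)$ satisfy $|\ell_i^{(k)}|\le L^k$ for $k=1,2,3$. Then the functional $\fF(V):=F\big((\int\ell_i(V_i)\,d\mu_i)_{i\le m}\big)$ satisfies
\[
 |\Ex\fF(V)-\Ex\fF(\cV)|\le C_aL^3R^{-1/30}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $a$ and one time $t=t_i$, and drop the index $i$. Let $\zeta:=R^{-1/120}$. Take a smooth function $\ell_0$ which equals $\log$ on $[1,\infty)$ and is constant on $(-\infty,0]$, and put $\ell(z):=\log\zeta+\ell_0(z/\zeta)$. Proposition~\ref{prop:ex} applies to $\ell$ with $L=C/\zeta$, and its error is then at most $C_a\zeta$.

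The variable $\cZ_{0,t-r^2}(1,g_{r^2})$ is a conditional expectation of $\cZ_{-r^2,t-r^2}(1,g_{r^2})$. Also $u_0\ge c$ and $g_{r^2}\ge c\,\mathcal U_r$. By Jensen's inequality and (F4), $\Ex\cV(x)^{-1}\lesssim1$. Since $|\log z-\ell(z)|\le C\zeta/z$, we get
\begin{equation}\label{eq:trunc}
 \Pro(\cV(x)\le3\zeta)\lesssim\zeta,\qquad\Ex|\log\cV(x)-\ell(\cV(x))|\lesssim\zeta .
\end{equation}
Apply Proposition~\ref{prop:ex} with a point mass at $x$ and a smooth function which equals $1$ below $2\zeta$ and $0$ above $3\zeta$. This gives $\Pro(V(x)\le2\zeta)\lesssim\zeta$. By \eqref{eq:lclt}, $\Ex|\bar u(x)-V(x)|\le CR^{-1/2}$, so $\Pro(\bar u(x)<\zeta)\lesssim\zeta$ as well. At each $x$,
\[
 \Ex|\log u_t-\ell(V)|\le\Ex\big[|\log u_t-\log\bar u|;\bar u\ge\zeta\big]+\Ex\big[|\log u_t-\ell(\bar u)|;\bar u<\zeta\big]+\Ex|\ell(\bar u)-\ell(V)|.
\]
The second term is $\lesssim\zeta^{1/2}$ by Proposition~\ref{prop:mom} and the Cauchy--Schwarz inequality. The third is at most $CR^{-1/2}/\zeta$. Proposition~\ref{prop:small} handles the first, and hence
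\begin{equation}\label{eq:replace}
 \lim_{a\to0}\limsup_{\beta\to0}\sup_x\Ex|\log u_t(x)-\ell(V(x))|=0.
\end{equation}

For the flat initial condition, \eqref{eq:trunc}, \eqref{eq:replace} and Proposition~\ref{prop:ex} with $F(z)=z$ give
\begin{equation}\label{eq:center}
 \lim_{a\to0}\limsup_{\beta\to0}|\Ex\log u_t^{\mathrm{flat}}(0)-c_{t,r}|=0.
\end{equation}
Return to the given initial condition. Replacing $u_0$ by $e^\fh$ changes $\log\cV_i$ by at most $\sup|H_0^\beta-\fh|$. So for each fixed $a$, Proposition~\ref{prop:ex}, \eqref{eq:trunc} and (F5) show that
\[
 \big(\ip{\ell(V_i)-c_{t_i,r},\varphi_i}\big)_{i\le m}\Longrightarrow\big(\cH_{t_i}(\fh,\varphi_i)\big)_{i\le m}.
\]
Since $H_t^\beta=\log u_t-\Ex\log u^{\mathrm{flat}}_t(0)$, the theorem follows from \eqref{eq:replace} and \eqref{eq:center} on letting $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SHF}]
Take $a=9/10$, so that $r=N^{-1/10}$. By \eqref{eq:dSHE} and Proposition~\ref{prop:mom}, $\Ex\ip{u_t-P_{r^2}u_{t-r^2},\varphi}^2\lesssim r^2$. Together with \eqref{eq:lclt} this gives $\Ex|\ip{u_{t_i}-V_i,\varphi_i}|\lesssim r$.

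The second moment of $\cZ_{0,t_i}(u_0,\varphi_i)-\ip{\cV_i,\varphi_i}$ is the part of \eqref{eq:covSHF} with $v+\tau>t_i-r^2$, and is at most $Cr^2$. It remains to apply Proposition~\ref{prop:ex} with $\ell_i(z)=z$ and $\mu_i$ proportional to $\varphi_i\,dx$.
\end{proof}

\section{Discrete SHE: Proof of Proposition~\ref{prop:dSHE}}\label{sect:dSHE}

\begin{proof}[Proof of Lemma~\ref{lem:exist} and Proposition~\ref{prop:dSHE}]
For finite $\Lambda\subset\Z^2$, let $h^\Lambda$ solve \eqref{eq:def} with the columns outside $\Lambda$ frozen. By Young's inequality, the drift of $q^{nh(x)}$ is at most $C_{n,q}(q^{nh(x)}+\sum_{y\sim x}q^{nh(y)})$. Stopping and Gronwall's inequality show that $h^\Lambda$ does not explode, and that it satisfies the moment bounds uniformly in $\Lambda$.

The rate $c_x$ increases with the neighboring heights, and the jumps have size one. Hence $h^\Lambda$ increases with $\Lambda$, to a limit $h$ with the same moment bounds. For fixed $x$ and $t$, the rates $c_x(h^\Lambda_s)$, $s\le t$, are bounded by $(2\kappa)^{-1}\sum_{y\sim x}q^{h_t(y)-h_0(x)}$. So only finitely many points of $\Pi_x$ matter, and the path of $h^\Lambda(x)$ on $[0,t]$ is eventually independent of $\Lambda$. Therefore $h$ solves \eqref{eq:def}.

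For any solution, $Z(x)$ jumps by $\kappa Z(x)$ at rate $2SZ(x)/(\kappa Z(x))$. Its drift is thus $2SZ-2Z=\frac12\Delta Z$, and its bracket grows at rate $2\kappa Z\,SZ$. This is \eqref{eq:dSHE}. Finally, any solution dominates every $h^\Lambda$, and hence $h$. If it has the stated first moment bound, then its transform has mean $p_tZ_0$, so it equals $h$.
\end{proof}

We next compute the covariance. The mild form of \eqref{eq:dSHE} is $Z_t=p_tZ_0+\int_0^tp_{t-s}\,dM_s$. It shows that $m_t(x):=\gamma\Ex[Z_t(x)SZ_t(x)]$ solves the renewal equation
\[
 m_t=\gamma\,p_tZ_0\cdot Sp_tZ_0+\gamma\int_0^tk_{t-s}*m_s\,ds,\qquad k_t(x):=p_t(x)Sp_t(x).
\]
Regard $k$ as a measure on $[0,\infty)\times\Z^2$, and let $J:=\sum_{n\ge0}\gamma^{n+1}k^{*n}$. We iterate the renewal equation from time $s$. For summable $\omega,\omega'$, this shows that the covariance of $\sum\omega Z_{s+t}$ and $\sum\omega'Z_{s+t}$ given $\sF_s$ is
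\begin{equation}\label{eq:cov}
 \int_{v\le t}J(dv,dz)\int_0^{t-v}d\tau\sum_y\big(p_\tau Z_s\cdot Sp_\tau Z_s\big)(y)\,\big(p_{t-v-\tau}\omega\cdot p_{t-v-\tau}\omega'\big)(y+z).
\end{equation}
In macroscopic variables the same formula holds with $u$, $P$, $\int dy$ and $J^N$ in place of $Z$, $p$, $\sum_y$ and $J$. Here $J^N$ is the image of $J$ under $(v,z)\mapsto(\e^2v,\e z)$.

The window \eqref{eq:window} is chosen to make $J^N$ close to $\cJ$. We use the Green function $G_\lambda:=\int_0^\infty e^{-\lambda t}p_{2t}\,dt$, which satisfies
\begin{equation}\label{eq:green}
 \Delta G_\lambda=\lambda G_\lambda-\ind_{\{0\}},\qquad 4\pi G_\lambda(0)=\log(32/\lambda)+o(1)\quad\text{as }\lambda\to0.
\end{equation}
The asymptotics follow from the classical formula $G_\lambda(0)=\frac{2}{\pi(4+\lambda)}\mathbf K(\frac4{4+\lambda})$, where $\mathbf K$ is the complete elliptic integral.

\begin{lemma}\label{lem:J}
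Let $\delta\in(0,1]$, and suppose that $\iota:=\e/\sqrt\delta$ is small enough. Then $J^N$ and $\cJ$ give mass at most $C$ to $[0,\delta]\times\R^2$. Suppose further that $A:[0,\infty)\times\R^2\to[-1,1]$ vanishes for $v\ge\delta$ and is $1$-Lipschitz for the norm $|v|/\delta+|z|/\sqrt\delta$. Then
\[
 \Big|\int A\,dJ^N-\int A\,d\cJ\Big|\le C\iota^{1/12}.
\]
\end{lemma}

\begin{proof}
For $|\xi|\le1$ put
\[
 d_t(\xi):=\sum_xe^{i\xi\cdot x}k_t(x)-\frac{1-e^{-t}}{4\pi t}e^{-t|\xi|^2/4}.
\]
For $t\ge1$, \eqref{eq:hk} gives $\sum_x|k_t(x)-g_t(x)^2|\le Ct^{-3/2}$. Poisson summation for $g_t^2=g_{t/2}/(4\pi t)$ then yields $|d_t(\xi)|\le C(1+t)^{-3/2}$. Since $k_t$ is even and $\sum|x|^2k_t(x)\le C$, we also have $|d_t(\xi)-d_t(0)|\le C|\xi|^2$. Hence, for $\operatorname{Re}\Lambda>0$ and $|\Lambda|\le1$, Frullani's integral gives
\[
 \hat k(\Lambda,\xi):=\int_0^\infty e^{-\Lambda t}\sum_xe^{i\xi\cdot x}k_t(x)\,dt
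 =-\frac{\log(\Lambda+|\xi|^2/4)}{4\pi}+c_0+O\big(|\Lambda|^{1/2}+|\xi|^{2/3}\big),
\]
where $c_0=\int_0^\infty d_t(0)\,dt$. As $\hat k(\lambda,0)=SG_\lambda(0)$, \eqref{eq:green} shows that $4\pi c_0=\log32-\pi$.

Let $\lambda:=e^{\theta+2}$. Rescale $J^N$ and $\cJ$ by $(v,z)\mapsto(v/\delta,z/\sqrt\delta)$, and then multiply them by $e^{-\lambda v}$. Call the resulting measures on $\R^3$ $\nu^N$ and $\nu$. For $\boldsymbol\xi=(\xi_0,\xi)\in\R^3$, (F3) gives
\[
 4\pi/\hat\nu(\boldsymbol\xi)=\log(\lambda-i\xi_0+|\xi|^2/4)-\theta-\log\delta,
\]
and the right side has real part at least $2$. When $\iota(1+|\boldsymbol\xi|)$ is small, \eqref{eq:window} gives
\begin{equation}\label{eq:match}
 4\pi\Big(\gamma^{-1}-\hat k\big(\iota^2(\lambda-i\xi_0),\iota\xi\big)\Big)=4\pi/\hat\nu(\boldsymbol\xi)+O\big(\iota^{2/3}(1+|\boldsymbol\xi|)^{2/3}\big).
\end{equation}
Taking $\boldsymbol\xi=0$, we see that the geometric series defining $\nu^N$ converges and has bounded mass. This proves the first assertion. It also shows that the left side of \eqref{eq:match} is $4\pi/\hat\nu^N(\boldsymbol\xi)$. Therefore $|\hat\nu^N-\hat\nu|\le C\iota^{2/3}(1+|\boldsymbol\xi|)$, a bound which is trivial for the remaining $\boldsymbol\xi$.

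Convolve both measures with a Gaussian of standard deviation $\rho:=\iota^{1/12}$. The resulting densities $f^N$ and $f$ differ by at most $C\iota^{2/3}\rho^{-4}$. Since $\nu$ has a bounded first moment, $f$ has mass at most $C\rho$ outside the ball of radius $1/\rho$. Thus
\[
 \int|f^N-f|\le2\int(f-f^N)_++|\hat\nu^N(0)-\hat\nu(0)|\le C(\iota^{2/3}\rho^{-7}+\rho)\le C\rho.
\]
The convolution changes the integral of a $C$-Lipschitz function by at most $C\rho$. We conclude by applying this to $e^{\lambda v}A(\delta v,\sqrt\delta z)$, extended evenly in $v$.
\end{proof}

\section{Moment Estimates: Proof of Propositions~\ref{prop:mom} and \ref{prop:small}}\label{sect:mom}

This section uses lattice units, so times are at most $t_*N^2$. We start with the third moment. The supersolution below is a sum over pairs, in the manner of Faddeev's decomposition for three-body problems.

\begin{lemma}\label{lem:three}
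We have $\Ex Z_t(x)^3\lesssim1$.
\end{lemma}

\begin{proof}
Write $[n]:=1+q+\dots+q^{n-1}$. The drift of $Z(x)^n$ is $[n]Z^{n-1}\frac12\Delta Z+2([n]-n)Z^n$. Distinct columns never jump together. Hence $\Ex\prod_{i=1}^3Z_t(x_i)$ evolves by the operator
\[
 \mathcal A:=\sum_{i=1}^3\frac{[n_i]}{n_i}\,\tfrac12\Delta_i+2\sum_{i=1}^3\Big(\frac{[n_i]}{n_i}-1\Big),\qquad n_i:=\#\{j:x_j=x_i\}.
\]
This is the analogue of the $q$-TASEP duality of \cite{BCS14}. The operator $\mathcal A$ is bounded on $\ell^\infty$ and has nonnegative off-diagonal entries. So, for each $\eta\in(0,\frac12]$, it is enough to find a bounded function $\Psi$ such that
\begin{equation}\label{eq:super}
 \Psi\ge1,\qquad\Psi(x,x,x)\le CN^{2\eta}\log N,\qquad\mathcal A\Psi\le7\lambda\Psi,
\end{equation}
where $\lambda:=K/N^2$ and $K=K(\eta,\theta)$.

Let $\psi(s):=\log(1+\frac1{\lambda s})$. Splitting the integral defining $G_\lambda(z)$ at time $1+|z|^2$ and using \eqref{eq:hk}, we get
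\begin{equation}\label{eq:G}
 |4\pi G_\lambda(z)-\psi(1+|z|^2)|\le C,\qquad|G_\lambda(z+e)-G_\lambda(z)|\le C/(1+|z|).
\end{equation}
For large constants $A$ and $B$ define
\[
 \varrho:=A+\sum_{i<j}|x_i-x_j|^2,\qquad\Phi:=e^{\eta\psi(\varrho)},\qquad
 W:=B+\sum_{i<j}\big(4\pi G_\lambda(x_i-x_j)-\psi(\varrho)\big),
\]
and let $\Psi:=\Phi W$. We will choose first the absolute constant $A$, then $B$, and then $K$. The constants $C$ below do not depend on $\eta$, $B$ or $K$.

Let $\mathsf n$ be the number of pairs $i<j$ with $x_i=x_j$. The function $\psi$ is decreasing, and $|\psi'(s)|\le1/s$. If $x_1=x_2$, then $\varrho\le A(1+|x_1-x_3|^2)$. So \eqref{eq:G} gives
\begin{equation}\label{eq:W}
 W\ge B-C\ \text{ everywhere},\qquad W\le B+C+\log(1/\lambda)\ \text{ if }\mathsf n\ge1.
\end{equation}

Let $\cL:=\frac12\sum_i\Delta_i$, and let $\nabla$ denote the increment under one of the twelve moves $x_i\mapsto x_i+e$. With $\bar x$ the center of mass, $\nabla\varrho=6e\cdot(x_i-\bar x)+2$. Summing over the moves,
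\[
 \tfrac12\sum\nabla\varrho=12,\qquad\tfrac12\sum(\nabla\varrho)^2=12(\varrho-A)+24\le12\varrho.
\]
Moreover $|\nabla\varrho|\le C\sqrt\varrho\le\varrho/2$ for large $A$. As a function of $\varrho$, $\Phi$ satisfies
\[
 -\frac\eta\varrho\le\frac{\Phi'}\Phi\le-\frac\eta\varrho+\eta\lambda,\qquad
 0\le\frac{\Phi''}\Phi\le\frac{\eta(1+\eta)}{\varrho^2},\qquad
 \frac{|\Phi'''|}\Phi\le\frac{C\eta}{\varrho^3}.
\]
For large $A$, Taylor's formula therefore yields
\begin{equation}\label{eq:LPhi}
 \cL\Phi\le12\Phi'+6\varrho\Phi''+C\eta\varrho^{-3/2}\Phi\le(6\lambda-2\eta/\varrho)\Phi.
\end{equation}
Next, \eqref{eq:green} and the bounds $\lambda\psi(\varrho)\le1/\varrho$ and $|\cL\psi(\varrho)|\le C/\varrho$ give
\begin{equation}\label{eq:LW}
 \cL W=\lambda\big(W-B+3\psi(\varrho)\big)-4\pi\mathsf n-3\cL\psi(\varrho)\le\lambda W-4\pi\mathsf n+C/\varrho.
\end{equation}

We claim that the cross term satisfies $|\sum\nabla\Phi\,\nabla W|\le C\Phi/\varrho$. For the terms $\psi(\varrho)$ in $W$ this is immediate. For $G_\lambda(z)$ with $z=x_1-x_2$, pair the move $x_1\mapsto x_1+e$ with the move $x_2\mapsto x_2-e$. Both change $z$ by $e$, and their increments of $\varrho$ add up to $6e\cdot z+4$. So their increments of $\Phi$ add up to $O((1+|z|)\Phi/\varrho)$, and the claim follows from \eqref{eq:G}.

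Combining the claim with \eqref{eq:LPhi} and \eqref{eq:LW}, and choosing $B=B(\eta)$ large, we obtain $W\ge1$ and
\[
 \cL\Psi\le7\lambda\Psi-4\pi\mathsf n\Phi-(2\eta W-C)\Phi/\varrho\le7\lambda\Psi-4\pi\mathsf n\Phi-\eta\Psi/\varrho.
\]

It remains to pass from $\cL$ to $\mathcal A$. The potential in $\mathcal A$ is at most $(1+\kappa)\gamma\mathsf n$. Also $0\le[n_i]/n_i-1\le2\kappa\mathsf n$, and $|\Delta_i\Psi|\le C(\Phi+\Psi/\varrho)$ because $|\nabla W|\le C$. Hence, for small $\beta$,
\[
 \mathcal A\Psi\le7\lambda\Psi+\mathsf n\gamma\Phi\big((1+\kappa)W+C-4\pi/\gamma\big).
\]
By \eqref{eq:gamma} and \eqref{eq:W}, the last term is nonpositive once $\log K$ exceeds $B$ by a large enough constant. This proves \eqref{eq:super}.
\end{proof}

We turn to the lower tail. The basic input is a bound for random walk bridges which does not depend on the endpoint.

\begin{lemma}\label{lem:bridge}
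Let $\omega\ge0$ be bounded and nonzero, and let $0<v<t$. The probability distribution $\pi_y(z):=p_v(z-y)\,p_{t-v}\omega(z)/p_t\omega(y)$ satisfies
\[
 \sum_z\pi_y(z)^2\le\mathsf k(t,v):=\frac1{4\pi(1+v)}+\frac C{(1+v)^{3/2}}+\frac C{1+t-v},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The law $\pi_y$ is a mixture of laws of bridges at time $v$. By convexity we may consider a single bridge, whose two coordinates are independent.

Consider one coordinate, with displacement $w$. Given the numbers of up and down jumps, the jump times are independent and uniform. If there are $n$ jumps in all, the characteristic function at time $v$ therefore has modulus at most $\varsigma^n$, where
\[
 \varsigma:=1-\frac{v(t-v)}{t^2}(1-\cos\xi)\in[\tfrac12,1].
\]
The mean of $\varsigma^n$ under the bridge is $I_w(\varsigma t)/I_w(t)$, where $I_w$ is the modified Bessel function.

By Bessel's equation, $\phi:=I_w'/I_w\ge0$ satisfies $\phi'(s)\ge1-\phi(s)/s-\phi(s)^2$. The function $1-1/s$ satisfies the reverse inequality for $s\ge1$, and it is nonpositive for $s\le1$. Thus $\phi(s)\ge1-1/s$, and
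\[
 I_w(\varsigma t)/I_w(t)\le\min\big(1,\varsigma^{-1}e^{-t(1-\varsigma)}\big)\le e^{-(t-2)_+(1-\varsigma)}.
\]
The right side is the characteristic function of the free walk at time $\bar v:=(t-2)_+v(t-v)/t^2$. By Parseval's identity, $\sum\pi_y^2\le p_{2\bar v}(0)$.

The lemma is trivial unless $t\ge4$ and $v,t-v\ge1$. In that case it follows from \eqref{eq:hk} and $1/\bar v\le(1+4/t)(1/v+1/(t-v))$.
\end{proof}

Fix $x\in\Z^2$ and $b>0$, and let $\omega(y):=e^{-b|y-x|_1}$. For a terminal time $T$, consider the positive martingale
\[
 Y_s:=\sum_yp_{T-s}\omega(y)\,Z_s(y),\qquad s\le T.
\]
It has no negative jumps. Define
\[
 \cK\phi(t):=\gamma e^b\int_0^t\mathsf k(t,v)\phi(t-v)\,dv,\qquad\Gamma_b(t):=\sup_{t'\le t}\sum_{n\ge0}\cK^n1(t').
\]

\begin{lemma}\label{lem:second}
Almost surely, $\Ex[Y_T^2|\sF_s]\le\Gamma_b(T-s)Y_s^2$. Moreover:
\begin{enumerate}
\item[(a)] $\Gamma_b(t)\le1+Ce^b\gamma\log(2+t)$ whenever $e^b\gamma\log(2+t)\le c$;
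\item[(b)] $\Gamma_b(t_*N^2)\lesssim1$ for $b=1/\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The values of $p_t\omega$ at neighboring sites have ratio at most $e^b$. By Lemma~\ref{lem:bridge} and the Cauchy--Schwarz inequality,
\[
 \sum_zp_v(z-y)\,Sp_v(z-y')\,p_{t-v}\omega(z)^2\le e^b\,\mathsf k(t,v)\,p_t\omega(y)\,p_t\omega(y').
\]
Expand $J$ in \eqref{eq:cov}, and apply this inequality to the spatial sums one at a time, starting with the latest. The term containing $\gamma^n$ is at most $\cK^n1(T-s)\,Y_s^2$. This proves the first assertion. Part (a) follows from $\cK1(t)\le Ce^b\gamma\log(2+t)$.

For (b), let $\phi(t):=e^{\lambda t}(1+t)^\eta$, with $\eta\in(0,1)$ and $\lambda=K/N^2$. By \eqref{eq:gamma}, for large $K=K(\eta,\theta)$,
\[
 \frac{\cK\phi}{\phi}\le\gamma e^b\Big(\frac1{4\pi}\log\frac1\lambda+\frac C\eta\Big)\le1-\gamma.
\]
Hence $\Gamma_b(t_*N^2)\le\phi(t_*N^2)/\gamma\le C_\eta N^{2\eta}\log N$.
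\end{proof}

\begin{lemma}\label{lem:tail}
There is an absolute constant $C_1$ with the following property. Let $n\ge1$ and $k\ge0$ be integers, and let $s\le T-n$. Put
\[
 \mathsf m:=\sum_y\omega(y)\,p_{T-n-s}Z_s(y),\qquad\mathsf m':=\sum_{|y-x|_1>n}\omega(y)\,p_{T-n-s}Z_s(y).
\]
Then
\[
 \Pro\big(Z_T(x)\le\tfrac12e^{-k-C_1n}\mathsf m\,\big|\,\sF_s\big)\le e^{-k/(4\Gamma_b(T-s))}+2e^k\frac{\mathsf m'}{\mathsf m}+e^{-n}.
\]
\end{lemma}

\begin{proof}
Let $Y$ have terminal time $T-n$, so that $Y_s=\mathsf m$, and write $\Gamma:=\Gamma_b(T-s)$. By right continuity, the bound of Lemma~\ref{lem:second} holds at any stopping time $\tau\in[s,T-n]$. Let $E$ be the event that $Y$ stays above $Y_\tau/2$ after time $\tau$. Optional stopping gives
\[
 Y_\tau\le\tfrac12Y_\tau+\Ex[Y_{T-n}\ind_E|\sF_\tau]\le\tfrac12Y_\tau+Y_\tau\sqrt{\Gamma\,\Pro(E|\sF_\tau)}.
\]
So $\Pro(E|\sF_\tau)\ge1/(4\Gamma)$. Apply this at the successive hitting times of the levels $2^{-j}\mathsf m$. Since $Y$ has no negative jumps, we get
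\[
 \Pro(Y_{T-n}\le e^{-k}\mathsf m|\sF_s)\le e^{-k/(4\Gamma)}.
\]
We bound the part of $Y_{T-n}$ with $|y-x|_1>n$ by Markov's inequality. Outside an event of conditional probability at most $e^{-k/(4\Gamma)}+2e^k\mathsf m'/\mathsf m$, we then have
\begin{equation}\label{eq:near}
 \sum_{|y-x|_1\le n}Z_{T-n}(y)>\tfrac12e^{-k}\mathsf m.
\end{equation}

It remains to move this mass to $x$. Let $y\sim y'$, and put $Q_v:=q^{h_t(y)-h_{t+v}(y')}$. Heights never decrease, so $Q_v$ jumps to $Q_v/q$ at rate at least $Q_v/(2\kappa)$. Its drift is thus at most $-Q_v^2/(2q)$, and Jensen's inequality gives $\Ex[Q_1|\sF_t]\le2q\le4$. Hence
\[
 \Ex[Z_t(y)/Z_{t+1}(y')|\sF_t]\le4e^2,
\]
which is also true for $y'=y$. Chaining $n$ such steps gives $\Ex[Z_{T-n}(y)/Z_T(x)|\sF_s]\le(4e^2)^n$ for $|y-x|_1\le n$. So for large $C_1$, the left side of \eqref{eq:near} exceeds $e^{C_1n}Z_T(x)$ with conditional probability at most $e^{-n}$.
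\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mom}]
The first bound is Lemma~\ref{lem:three}. The positive part of $\log Z_T(x)$ is controlled by $\Ex Z_T(x)\le C$. For the negative part we have the deterministic bound $\log Z_T(x)\ge-C-2T$, so we may assume that $T\ge N^{2\eta}$.

Apply Lemma~\ref{lem:tail} with $s=0$, $b=1/\log N$, $k=\lfloor N^\eta\rfloor$ and $n=\lfloor N^{2\eta}\rfloor$. Here $\mathsf m\ge c$ and $\mathsf m'\le Cb^{-2}e^{-bn/2}$. By Lemma~\ref{lem:second}(b), for small $\beta$,
\[
 \Pro\big(\log Z_T(x)\le-CN^{2\eta}\big)\le\exp(-N^{\eta/2}).
\]
With the deterministic bound, this gives $\|\log Z_T(x)\|_2\le C_\eta N^{2\eta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $T:=N^2t$ and $s:=T-R^2$. For $x\in\Z^2$ put
\[
 \bar Z:=p_{R^2}Z_s(x),\qquad X:=\log\big(Z_T(x)/\bar Z\big).
\]
With $n_0:=\lfloor R^{1/4}\rfloor$, define
\[
 \Xi:=\sum_{n=0}^{n_0}\sum_ye^{-|y-x|_1/2}\,\big|p_{R^2-n}Z_s(y)-\bar Z\big|.
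\]
By \eqref{eq:hk}, each difference has mean at most $C(n+|y-x|_1)/R$, so $\Ex\Xi\le CR^{-1/2}$. By Proposition~\ref{prop:mom}, $\|X\ind_{\{\bar Z\ge R^{-1/8}\}}\|_2\lesssim1$. For fixed $a$ we may therefore discard any event of probability $O(R^{-1/4})$. In particular, it suffices to work on
\[
 E:=\{\bar Z\ge R^{-1/8},\ \Xi\le R^{-1/4}\}\in\sF_s,
\]
where $\Xi\le R^{-1/8}\bar Z$.

Take $e^b=a^{-1/2}$, with $a$ small. For small $\beta$, Lemma~\ref{lem:second}(a) and \eqref{eq:gamma} give $\Gamma_b(R^2)\le1+C\sqrt a\le2$. In the rest of the proof, constants do not depend on $a$.

We have $Z_T(x)\le Y_T$. On $E$ we also have $Y_s\le(1+Ce^{-b})\bar Z+\Xi$. Since $\Ex[e^X|\sF_s]=1$, Lemma~\ref{lem:second} yields
\begin{equation}\label{eq:X2}
 \Ex[(e^X-1)^2;E]\le C\sqrt a+CR^{-1/8}.
\end{equation}
Next let $1\le n\le n_0$. On $E$, the quantities in Lemma~\ref{lem:tail} satisfy $\mathsf m\ge\bar Z/2$ and $\mathsf m'\le Ce^{-n/2}\bar Z$, because $b\ge1$. Taking $k=\lfloor n/4\rfloor$ we get
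\begin{equation}\label{eq:Xtail}
 \Pro(X\le-Cn;\,E)\le Ce^{-cn}.
\end{equation}
The event in \eqref{eq:Xtail} with $n=n_0$ can be discarded. For any $A\ge1$ we have $|X|\le e^A|e^X-1|$ on $\{X\ge-A\}$. So \eqref{eq:X2} and \eqref{eq:Xtail} imply
\[
 \limsup_{\beta\to0}\sup_x\Ex[|X|;E]\le Ce^Aa^{1/4}+Ce^{-cA}.
\]
Let $a\to0$, and then $A\to\infty$.
\end{proof}

\section{The Exchange Argument: Proof of Proposition~\ref{prop:ex}}\label{sect:ex}

We return to macroscopic units, and take $\cZ$ independent of the particle system. For $s\le t-r^2$ and $x\in\R^2$, we call
\begin{equation}\label{eq:U}
 U(dy):=\cZ_{s,t-r^2}\big(dy,g_{r^2}(\cdot-x)\big)
\end{equation}
a \emph{test measure} at time $s$. For $s=t-r^2$ this means $g_{r^2}(y-x)\,dy$. The \emph{scale} of $U$ is $\sigma_U:=\sqrt{t-s}\ge r$, and its \emph{envelope} is $w_U(y):=\sigma_U^{-2}e^{-|y-x|/\sigma_U}$.

\begin{lemma}\label{lem:U}
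Let $n\ge1$ and $\eta>0$. If $Q$ is a square of side $\rho\le\sigma_U$ containing $y$, then
\[
 \|U(Q)\|_n\le C_{n,\eta}(\rho r)^{-\eta}\rho^2w_U(y).
\]
Consequently, for $0<\tau\le\sigma_U^2$,
\begin{equation}\label{eq:Ubd}
 \|\chi_\tau*U(y)\|_3\le C_\eta(\tau r)^{-\eta}w_U(y),\qquad\|P_\tau U(y)\|_3\lesssim w_U(y).
\end{equation}
\end{lemma}

\begin{proof}
We recall the following from \cite{GQT21} and \cite[Section~2.1]{Tsa24}. We have $\Ex\cZ_{0,t}(f,\varphi)^n=\ip{f^{\otimes n},\mathcal Q(t)\varphi^{\otimes n}}$, where $\mathcal Q$ is a self-adjoint semigroup on $L^2(\R^{2n})$. It equals the heat semigroup $\mathcal P(t)$ plus the sum of the time convolutions
\[
 \mathcal P_{\alpha_1}^**\cJ_{\alpha_1}*\mathcal P_{\alpha_1\alpha_2}*\cJ_{\alpha_2}*\dots*\cJ_{\alpha_k}*\mathcal P_{\alpha_k},
\]
over $k\ge1$ and pairs $\alpha_i\subset\{1,\dots,n\}$ with $\alpha_i\ne\alpha_{i+1}$. The kernels $\mathcal P_\alpha$ and $\mathcal P_{\alpha\alpha'}$ are the heat kernel restricted to the indicated diagonals. The kernel $\cJ_\alpha(t)$ is $4\pi j(t)$ times a heat kernel on the diagonal $\alpha$. For each $p\in(1,\infty)$, with conjugate exponent $p'$, the operator norms on $L^p$ satisfy
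\[
 \|\mathcal P_\alpha(t)\|\le Ct^{-1/p},\qquad\|\mathcal P_\alpha^*(t)\|\le Ct^{-1/p'},\qquad\Big\|\int_0^\infty\mathcal P_{\alpha\alpha'}(t)\,dt\Big\|\le C.
\]
The last bound goes back to \cite[Lemma~6.8]{CSZ23}. All kernels are nonnegative and nondecreasing in $\theta$.

The Laplace transform of $\cJ_\alpha$ has norm at most $4\pi/(\log\lambda-\theta)$. So the series for the resolvent $\mathcal R:=\int_0^\infty e^{-\lambda t}\mathcal Q(t)\,dt$ converges on $L^p$ for large $\lambda$. Define $\tilde p>p$ by $1/\tilde p=(1-\frac1{2n})/p$. Then $\mathcal P(t)$ maps $L^p$ to $L^{\tilde p}$ with norm $Ct^{-1/(2p)}$. Also $\mathcal P_\alpha^*(t)=\mathcal P(t/2)\mathcal P_\alpha^*(t/2)$ does so with norm $Ct^{-1+1/(2p)}$. Hence $\mathcal R$ maps $L^p$ to $L^{\tilde p}$.

Now fix $p\in(1,2)$. By iteration and interpolation, for large $\lambda$ some power $\mathcal R^k$ maps $L^2$ to $L^{p'}$. By duality it maps $L^p$ to $L^2$. The spectral theorem gives $\mathcal Q(1)=\mathcal R^k\mathcal B\mathcal R^k$ with $\mathcal B$ bounded on $L^2$. So $\mathcal Q(1)$ maps $L^p$ to $L^{p'}$. By scaling and monotonicity in $\theta$,
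\begin{equation}\label{eq:Lp}
 \|\cZ_{0,\tau}(f,\varphi)\|_n\le C_{n,p}\,\tau^{1-2/p}\|f\|_{L^p}\|\varphi\|_{L^p},\qquad\tau\le t_*,\quad f,\varphi\ge0.
\end{equation}

The variable $U(Q)$ is a conditional expectation of $\cZ_{s,t-r^2/2}(\ind_Q,g_{r^2/2}(\cdot-x))$. Taking $p$ close to $1$ in \eqref{eq:Lp} gives $\|U(Q)\|_{2n}\le C(\rho r)^{-\eta}\rho^2\sigma_U^{-2}$. On the other hand, $\Ex U(Q)\le C_K\rho^2\sigma_U^{-2}e^{-K|y-x|/\sigma_U}$ for every $K$. Interpolation proves the first claim. To get \eqref{eq:Ubd}, sum it over squares of side $\sqrt\tau$ and over cells, respectively, using \eqref{eq:hk} in the second case.
\end{proof}

Consider one time step $[s,s+\delta]$, and put $f:=u_s$. Let $\sG$ be generated by the particle system up to macroscopic time $s$ and by the SHF after time $s+\delta$. For a test measure $U=\cZ_{s+\delta,t-r^2}(\cdot,\varphi)$, with $\varphi=g_{r^2}(\cdot-x)$, set
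\[
 X_U:=\ip{u_{s+\delta}-P_\delta f,U},\qquad\widetilde X_U:=\cZ_{s,t-r^2}(f,\varphi)-\ip{g_\delta f,U}.
\]
Given $\sG$, both families are centered. Their covariances are given by \eqref{eq:cov} and \eqref{eq:covSHF} respectively, over a time $\delta$ and with test measures in place of test functions. For $X_U$ this follows from independence. For $\widetilde X_U$, apply (F3) with $m_k*U$ and use (F1). The bound \eqref{eq:Ubd} and dominated convergence in \eqref{eq:covSHF} show that these approximations converge in $L^2$.

\begin{lemma}\label{lem:step}
Let $U,U'$ be test measures at time $s+\delta$ with scales at least $\sigma$. Suppose that $\delta\le1$, that $\alpha:=\delta/\sigma^2\le1$, and that $\iota:=\e/\sqrt\delta$ is small. Then, for every $\sG$-measurable $\Theta$ with $|\Theta|\le1$,
\begin{align}
 \Ex|\ip{P_\delta f-g_\delta f,U}|&\le C\iota^{1/2},\label{eq:first}\\
 \big|\Ex[\Theta(X_UX_{U'}-\widetilde X_U\widetilde X_{U'})]\big|&\lesssim\alpha\,\iota^{1/24},\label{eq:second}\\
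 \Ex|X_U|^3+\Ex|\widetilde X_U|^3&\lesssim\alpha^{5/4}.\label{eq:third}
\end{align}
\end{lemma}

The bound \eqref{eq:first} follows from \eqref{eq:lclt}, because $f$ and $U$ are independent, $\Ex f\le C$ and $\Ex U(\R^2)=1$. For the other two bounds we use $\|f(y)\|_3\lesssim1$ and $\int w_Uw_{U'}\le C\sigma^{-2}$.

\begin{proof}[Proof of \eqref{eq:second}]
By the covariance formulas, the expectation equals $\int A^N\,dJ^N-\int A\,d\cJ$. Here, for $v\le\delta$,
\[
 A(v,z):=\int_0^{\delta-v}d\tau\int dy\ \Ex\Big[\Theta\,(g_\tau f)^2(y)\,\big(g_{\delta-v-\tau}U\cdot g_{\delta-v-\tau}U'\big)(y+z)\Big].
\]
The function $A^N$ is the same expression with $P_\tau f\cdot SP_\tau f$ in the first factor and $P$ in place of $g$ in the second. Both vanish for $v>\delta$.

Put $\rho:=\iota^{1/24}$. Define $A^\rho$ as $A$, but with $\tau$ restricted to $\rho\delta\le\tau\le\delta-v-\rho\delta$. By \eqref{eq:Ubd}, with $\eta$ arbitrarily small, the omitted ranges of $\tau$ contribute $\lesssim\rho\delta/\sigma^2$ to $A$ and to $A^N$. On the remaining range, \eqref{eq:lclt} applies with the factor $(\iota^2/\rho)^{1/4}\le\rho$. Hence
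\[
 |A-A^\rho|+|A^N-A^\rho|\lesssim\alpha\rho,\qquad|A^\rho|\lesssim\alpha.
\]
We also have $\sqrt\tau|\nabla g_\tau|+\tau|\partial_\tau g_\tau|\le C\chi_\tau$. So the Lipschitz constant of $A^\rho$, for the norm in Lemma~\ref{lem:J}, is $\lesssim\alpha/\rho$. That lemma now bounds the difference of the two integrals by $\lesssim\alpha\rho+\alpha\iota^{1/12}/\rho=2\alpha\iota^{1/24}$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:third}]
Given $\sG$, the variable $X_U$ is the terminal value of a martingale. Its predictable bracket is
\[
 \gamma\int_0^\delta d\tau\int dy\,(P_{\delta-\tau}U)^2\,u_{s+\tau}Su_{s+\tau}.
\]
By \eqref{eq:Ubd} and Proposition~\ref{prop:mom}, this has $L^{3/2}$ norm $\lesssim\alpha$. The sum of the cubes of the jumps has mean
\[
 \e^2\kappa\gamma\int_0^\delta d\tau\int dy\ \Ex\big[(P_{\delta-\tau}U)^3u_{s+\tau}^2Su_{s+\tau}\big]\lesssim\e^2\delta\sigma^{-4}\le\alpha^2.
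\]
The Burkholder--Rosenthal inequality gives $\Ex|X_U|^3\lesssim\alpha^{3/2}$.

For $\widetilde X_U$ we use independence in space. By Fatou's lemma we may assume that $f$ is supported on finitely many cells. By (F2) we may work with the mollified SHE and remove the mollification at the end. Write $\widehat U:=\cZ_{s,t-r^2}(\cdot,\varphi)$. This is a test measure whose scale $\hat\sigma$ lies in $[\sigma_U,2\sigma_U]$.

Let $d\ge\sqrt\delta$ be $\sigma\alpha^{5/12}$ rounded up to a multiple of $\e$. Partition $\R^2$ into squares $B$ of side $d$, each a union of cells. In the Feynman--Kac formula, split
\[
 \ip{f,\widehat U}=\sum_BZ_B+Z_{\mathrm{far}}.
\]
Here $Z_B$ is the contribution of paths which start in $B$ and stay within distance $d$ of their starting point during $[s,s+\delta]$. Note that $\widetilde X_U=\ip{f,\widehat U}-\Ex[\ip{f,\widehat U}|\sG]$.

When the mollification scale is small, the squares fall into $25$ classes within each of which the $Z_B$ are independent given $\sG$. Also $0\le Z_B\le\ip{f\ind_B,\widehat U}$. Burkholder's inequality and Lemma~\ref{lem:U}, applied to each cell, give in the limit
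\[
 \Big\|\sum_B\big(Z_B-\Ex[Z_B|\sG]\big)\Big\|_3^2\le C\sum_B\|Z_B\|_3^2\lesssim\sum_B\Big(\int_Bw_{\widehat U}\Big)^2\le\frac{Cd^2}{\sigma^2}\le C\alpha^{5/6}.
\]

Next write $Z_{\mathrm{far}}=\sum_Qf(Q)Z_Q'$, where $Q$ runs over the cells and $f(Q)$ is the value of $f$ on $Q$. Then $0\le Z_Q'\le\widehat U(Q)$. The Brownian maximal inequality gives $\Ex Z_Q'\le C\e^2\hat\sigma^{-2}e^{-d^2/(4\delta)}$. We use $\|Z_Q'\|_3\le\|Z_Q'\|_1^{1/6}\|\widehat U(Q)\|_5^{5/6}$ and Lemma~\ref{lem:U}, and sum over $Q$. This gives
\[
 \|Z_{\mathrm{far}}\|_3\lesssim e^{-d^2/(24\delta)}\le\exp(-\alpha^{-1/6}/24)\le C\alpha^{5/12}.
\]
Hence $\|\widetilde X_U\|_3\lesssim\alpha^{5/12}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
We choose a partition $0=s_0<\dots<s_K=\max_it_i-r^2$ which contains all the times $t_i-r^2$. For the step $[s_k,s_{k+1}]$, call $i$ \emph{active} if $t_i-r^2\ge s_{k+1}$. Put $\delta:=s_{k+1}-s_k$, and let $\sigma^2$ be the minimum of $t_i-s_{k+1}$ over the active $i$. Between consecutive times $t_i-r^2$, and before the first one, we let $\sigma^2$ decrease geometrically to $r^2$. For small $\beta$ this can be done so that
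\begin{equation}\label{eq:steps}
 \tfrac12R^{-1/4}\le\alpha=\delta/\sigma^2\le R^{-1/4},\qquad K\le CR^{1/4}\log N.
\end{equation}
Since $\sigma\ge r=\e R$, every step has $\iota\le CR^{-7/8}$.

Now run the particle system up to time $s_k$ and the SHF afterwards. That is, set
\[
 V^k_i(x):=\begin{cases}V_i(x)&\text{if }t_i-r^2\le s_k,\\
 \cZ_{s_k,t_i-r^2}\big(u_{s_k},g_{r^2}(\cdot-x)\big)&\text{otherwise.}\end{cases}
\]
Then $V^0=\cV$ and $V^K=V$.

Fix $k$, and let $f=u_{s_k}$. If $i$ is inactive, then $V_i^k=V_i^{k+1}$, and we call this field $\bar V_i$. If $i$ is active, let $U=U_{i,x}$ be the test measure \eqref{eq:U} at time $s_{k+1}$ with $t=t_i$, and put $\bar V_i(x):=\ip{g_\delta f,U}$. Then
\[
 V^k_i(x)=\bar V_i(x)+\widetilde X_U,\qquad V^{k+1}_i(x)=\bar V_i(x)+X_U+\ip{P_\delta f-g_\delta f,U}.
\]
The field $\bar V$ is $\sG$-measurable.

By \eqref{eq:first}, dropping the last term changes $\Ex\fF(V^{k+1})$ by at most $CL\iota^{1/2}$. We expand $\fF(\bar V+X)$ and $\fF(\bar V+\widetilde X)$ to second order around $\bar V$. The terms of order zero agree, and the terms of order one have mean zero. The terms of order two are integrals of the products $X_UX_{U'}$, respectively $\widetilde X_U\widetilde X_{U'}$, against the measures $\mu_i$ and $\mu_i\otimes\mu_j$. The coefficients are the same in both expansions, and they are $\sG$-measurable and bounded by $L^2$, so \eqref{eq:second} applies. By H\"older's inequality, the remainder is at most
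\[
 CL^3\sum_{i\text{ active}}\int|X_{U_{i,x}}|^3\,|\mu_i|(dx),
\]
and likewise for $\widetilde X$. Therefore
\[
 |\Ex\fF(V^{k+1})-\Ex\fF(V^k)|\lesssim L^3\big(\iota^{1/2}+\alpha\iota^{1/24}+\alpha^{5/4}\big).
\]
Summing over $k$ and using \eqref{eq:steps}, we obtain
\[
 |\Ex\fF(V)-\Ex\fF(\cV)|\lesssim L^3\big(R^{-3/16}+R^{-7/192}+R^{-1/16}\big).
\]
All three exponents exceed $1/30$, and $R=N^a$. Choosing $\eta$ small in the definition of $\lesssim$ completes the proof.
\end{proof}

\end{document}
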